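# Twisted complexes are embedded Lagrangians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lagrangian surgery removes a self-intersection, but usually changes the corresponding object of the Fukaya category. We show that in a closed symplectic manifold of dimension at least six, every self-intersection can be removed without changing this object. It follows that every twisted complex of unobstructed immersed Lagrangians is isomorphic, in the $\mathbb Z/2$-graded Fukaya category, to one connected embedded Lagrangian with a bounding cochain. The statement is false in lower dimensions and false for the $\mathbb Z$-graded category. The proof combines explicit surgery traces with a criterion for a Lagrangian cobordism to induce an isomorphism, which involves only its smallest holomorphic curves.

## 1. Introduction

### 1.1. Overview: Twisted complexes

The derived Fukaya category is obtained from a category of Lagrangians by formally adding direct sums and mapping cones. A basic problem is to decide which of these formal objects are geometric.

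Immersions give one answer. In the Floer theory of Akaho and Joyce [AJ], a twisted complex is a bounding cochain on the union of its constituents; see [Joy, Li]. Biran and Cornea [BC20] describe the derived category of an exact manifold in terms of marked immersed Lagrangians and their cobordisms. Immersions also appear when one composes Lagrangian correspondences [Fuk].

Much less is known about embedded representatives. The results we know of treat special objects, such as spherical objects on surfaces [AS] or cones on a single intersection point. This leaves two questions. Do immersed Lagrangians give objects which embedded ones do not? Are embedded Lagrangians closed under cones?

### 1.2. Overview: Surgery and self-intersections

Polterovich surgery [Pol] removes any transverse double point $x$. In Floer theory it corresponds to turning on a coefficient at $x$ [FOOO07, BC13]. Palmer and Woodward [PW] prove that surgery preserves the object when $x$ is odd and the bounding cochain already has a coefficient of the right valuation at $x$.

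Haug [Hau] introduced surgeries of higher index, based on a handle from [ALP]; see [DR] for the Legendrian version. Hicks [Hic] decomposes Lagrangian cobordisms into the traces of these surgeries. He finds teardrops on each trace which pair its handle with its double point, so that surgery trades a self-intersection for topology. These surgeries require a Whitney isotropic sphere through $x$ with a standard neighborhood.

Neither operation applies to a general double point of a general object. Flexible methods [EEMS] do remove general double points, but give no control of Floer theory.

### 1.3. Outline and results

We show that the trade is always possible. A *brane* is a closed, oriented, relatively spin Lagrangian immersion with transverse double points, together with a bounding cochain. We work in the $\mathbb Z/2$-graded Fukaya category over the Novikov field, as constructed in [Fuk].

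**Theorem** (Restatement of Theorem 5.3.3). *Let $X$ be a closed connected symplectic manifold of dimension $2n\ge 6$. Every twisted complex of branes in $X$ is isomorphic to a connected embedded Lagrangian with a bounding cochain.*

Thus neither twisted complexes nor immersions add isomorphism classes: the category of connected embedded Lagrangians is already triangulated. The theorem follows from a local statement.

**Theorem** (Restatement of Theorem 5.3.2). *Let $n\ge3$, and let $(L,b)$ be a brane with connected image. Every neighborhood of the image contains a connected embedded Lagrangian, homologous to $L$, with a bounding cochain making it isomorphic to $(L,b)$.*

Both the dimension bound and the $\mathbb Z/2$-grading are necessary (Proposition 6.2.1).

The idea is as follows. Write the two sheets at $x$ as the graphs of $\pm dQ$ for a quadratic form $Q$, and dig a crater in the graph of $Q$ at its critical point. Surgery along the rim of the crater turns $x$ into topology without changing the object. It leaves a new double locus $Z$ at the floor of the crater. When $L$ is connected, a rank count shows that the Floer class of $Z$ is exact. We can therefore turn on a coefficient at $Z$ without changing the object, and then remove $Z$ by surgery.

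Section 2 states the results which we take from [Fuk]. Section 3 shows that a small cobordism which is unobstructed at low energy induces an isomorphism to all orders. This is a statement of the kind conjectured in [Hic, §3.3], with an additional hypothesis. Section 4 constructs the cobordisms and uses no holomorphic curves. Section 5 proves the theorems, and Section 6 gives applications and limits.

## 2. Background

### Notation

$X$ is a closed connected symplectic manifold of dimension $2n$, with a fixed compatible almost complex structure $J$ and a fixed background class for relative spin structures. Outside of local models, a *Lagrangian* is a closed, oriented, relatively spin Lagrangian immersion with clean self-intersections. It need not be connected. We write $\Lambda_0$ and $\Lambda$ for the real Novikov ring and field, $T$ for the Novikov variable, and $\mathbf e$ for units. The total real Betti number of a space $Y$ is $\beta(Y)$.

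### 2.1. Immersed Floer cohomology

We use three results of Fukaya [Fuk], which build on [FOOO09, AJ]. We will never need to count a moduli space.

**(F1) The category** [Fuk, §3]. A finite collection of cleanly intersecting Lagrangians forms a curved, strictly unital, $\mathbb Z/2$-graded filtered $A_\infty$ category with
$$CF(L,L')=\Omega(L\times_XL';\Theta)\,\widehat\otimes\,\Lambda_0 .$$
Here $\Theta$ is an orientation local system, trivial on the diagonal of $L\times_XL$. The coefficient of $T^A$ in $m_k$ is built from moduli spaces of stable $J$-holomorphic polygons of total area $A$. It vanishes if these are empty, and its degree is given by the index formula. The area zero part of $m_1$ is $\pm d$. Different auxiliary choices are related by homotopy equivalences which are built from polygons in the same way.

**(F2) The tri-module** [Fuk, §§5–7]. Let $\Sigma$ be another closed symplectic manifold. For Lagrangians $C\subset\Sigma$, $K\subset(-\Sigma)\times X$ and $L\subset X$ with clean fiber product, the spaces
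$$CF(C,K,L)=\Omega(C\times_\Sigma K\times_XL;\Theta)\,\widehat\otimes\,\Lambda_0$$
form a unital tri-module over the three curved categories. Its operations $\mathfrak n$ are built as in (F1) from quilted strips. These are pairs of holomorphic maps to $\Sigma$ and $X$, joined along a seam on $K$.

Suppose that $L_C=C\times_\Sigma K$ is cut out transversely and belongs to our collection. Let $\mathbf 1\in CF(C,K,L_C)$ be the function $1$ on the diagonal. Modulo positive powers of $T$, the element $\mathbf 1$ is closed, and $\mathfrak n(\mathbf 1;\cdot):CF(L_C,L)\to CF(C,K,L)$ is an isomorphism.

**(F3) Hamiltonian invariance** [Fuk, §§13–15]. A Hamiltonian diffeomorphism takes a brane to an isomorphic brane. The isomorphism and its inverse are defined over $\Lambda_0$ after multiplication by $T^\ell$, as are the homotopies from their compositions to the units. Here $\ell$ is at most a universal multiple of the Hofer norm.

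A *bounding cochain* is an odd $b\in CF(L,L)$ of positive valuation with $m_0^b:=\sum_k m_k(b,\dots,b)=0$. Objects are *isomorphic* if they are isomorphic in the cohomology category over $\Lambda$. Each new Lagrangian that we construct will be perturbed to be transverse to the earlier ones. When we enlarge the collection, we keep $J$ and transport bounding cochains using (F1).

### 2.2. Actions and degrees

Let $U$ be an open set with a primitive of $\omega$ and a trivialization of $2c_1$. Consider exact graded Lagrangians in $U$. Each component of $L\times_XL'$ has an integer *degree* and an *action* $\mathfrak a$, which is the difference of the primitives on the two sheets. A *generator* is a homogeneous differential form on such a component. Its degree is that of the component plus its degree as a form.

Reversing the order of the sheets negates the action. It takes a component of dimension $i$ and degree $d$ to one of degree $\dim L-i-d$. The area of a polygon in $U$ is the action of its output minus the actions of its inputs.

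We compute with the following standard rule. Suppose two sheets in a cotangent bundle are the graphs of $\pm dG$, with primitives $\pm G$. They meet along $\operatorname{Crit}G$. In one of the two orders, a Morse–Bott component has action $2G$ and degree $\operatorname{ind}G+c$, where the constant $c$ is determined by the gradings. If the sheets are joined along a cusp edge $G=x^{3/2}$, then $c=1$. For example, the positive action generator of the Whitney sphere has degree $n+1$, as in [Hic, §4.3].

## 3. Small cobordisms induce isomorphisms

### 3.1. Approximate isomorphisms

**Definition 3.1.1.** Let $b$ be odd and of positive valuation. The pair $(L,b)$ is an *$E$-object* if $m_0^b\equiv0 \bmod T^E$. The $E$-objects form an uncurved $A_\infty$ category over $R_E=\Lambda_0/T^E$, whose cohomology we denote by $H_E$. Two of them are *$\ell$-isomorphic modulo $T^E$* if there are even morphisms $\varphi,\psi$ between them in $H_E$ whose compositions are both $T^\ell\mathbf e$.

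Approximate isomorphisms compose, and the losses $\ell$ add. The next result is a version of Fukaya's cyclic element lemma [Fuk, §6] which allows such a loss.

**Proposition 3.1.2.** *Let $b$ be a bounding cochain on $L$. Suppose that an $E$-object $(L',b')$ is $\ell$-isomorphic to $(L,b)$ modulo $T^E$, with $E>4\ell$. Then $L'$ has a bounding cochain $b''\equiv b'\bmod T^{E-2\ell}$ with $(L',b'')\cong(L,b)$.*

*Proof.* After twisting the operations, we may take $b=b'=0$. Lift the approximate isomorphism to $\varphi_0\in CF(L,L')$. For odd $c\in CF(L',L')$ of positive valuation and even $\varphi\in CF(L,L')$, put
$$F(c,\varphi)=\Big(\sum_k m_k(c,\dots,c),\ \sum_k m_{k+1}(\varphi,c,\dots,c)\Big).$$
We have $F(0,\varphi_0)\equiv0\bmod T^E$, and we want to solve $F=0$. Define
$$D_{c,\varphi}(x,z)=\big(m_1^cx,\ m_1^cz-(-1)^{|x|}m_2^c(\varphi,x)\big).$$
This is the derivative of $F$, and the $A_\infty$ relations give $D_{c,\varphi}F(c,\varphi)=0$.

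Put $E'=E-2\ell$. Modulo $T^{E'}$, the operator $D_0=D_{0,\varphi_0}$ is the differential on the cone of multiplication by $\varphi_0$. The kernel and cokernel of this multiplication on cohomology are killed by $T^\ell$. So the cohomology of the cone is killed by $T^{2\ell}$.

Suppose that $(c,\varphi)\equiv(0,\varphi_0)\bmod T^{E'}$ and $F(c,\varphi)=T^vz$, with $v\ge E$ and $z$ defined over $\Lambda_0$. Then $D_0z\equiv0\bmod T^{E'}$, so $T^{2\ell}z\equiv D_0\xi \bmod T^{E'}$ for some $\xi$. Subtract $T^{v-2\ell}\xi$ from $(c,\varphi)$. The new value of $F$ has valuation at least
$$\min\big(v-2\ell+E',\ 2(v-2\ell)\big)\ge v+(E-4\ell).$$
The iteration therefore converges to a zero $(c,\varphi)\equiv(0,\varphi_0)\bmod T^{E'}$ of $F$. We set $b''=c$.

For $N=L$ or $L'$, consider the cone of multiplication by $\varphi$ from $CF(L',N)$ to $CF(L,N)$. As above, each cocycle $z$ satisfies $T^{2\ell}z=D\xi+T^{E'}z'$ for another cocycle $z'$. Since $E'>2\ell$, iterating shows that $T^{2\ell}z$ is exact. Both cones are thus acyclic over $\Lambda$, and $\varphi$ is an isomorphism. ∎

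### 3.2. Floer theory at low energy

**Claim 3.2.1.** *Let $L$ be a Lagrangian whose double loci are points and circles, each with two preimages. There are arbitrarily small neighborhoods $U_0\Subset U$ of $L$, and a constant $0<E_L<1/100$, with the following properties.*

*(a) A stable holomorphic curve of area less than $E_L$, with nonempty boundary contained in $U_0$, lies in $U$.*

*(b) Prescribe an action and a degree for one order of the sheets at each double locus. Then $U$ has a primitive and a grading for which $L$ is exact and graded with these values.*

*Proof.* Take $U$ to be the self-plumbing of a disk cotangent bundle of $L$. Part (a) is the monotonicity lemma, applied at a point of $\partial U$.

The standard primitives and gradings on the cotangent bundle and on the plumbing charts patch together, and they make $L$ exact and graded. Let $\theta:L\to\mathbb R$ be constant near each preimage of a double locus. The pullback of $d\theta$ to the cotangent bundle extends by zero to a closed form on $U$. Adding it to the primitive changes the actions arbitrarily. Twisting the grading by $e^{2\pi i\theta}$, where the constants are integers, does the same for the degrees. ∎

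For exact graded Lagrangians in $U_0$, (F1) now gives the following.

> **(★)** Modulo $T^{E_L}$, the operation $m_k$ has degree $2-k$. An output $g$ of $m_k(g_1,\dots,g_k)$ appears only with the power $T^{\mathfrak a(g)-\sum\mathfrak a(g_i)}$.

Choosing all actions to be zero shows that $L$ bounds no polygons with area in $(0,E_L)$. Hence $m_0\equiv0$ and $m_1\equiv\pm d$ modulo $T^{E_L}$. It also follows that for $E\le E_L$, the condition $b\equiv0\bmod T^E$ is preserved by changes of auxiliary choices.

### 3.3. Slices

Let $\Sigma=\mathbb R^2/\mathbb Z^2$, with coordinates $(\tau,y)$. We identify the annulus $|y|<1/10$ in $-\Sigma$ with part of $T^*S^1$. The *slice* of a Lagrangian $K\subset(-\Sigma)\times X$ at a regular value of $\tau$ is the projection of that level set to $X$. It inherits an orientation and a relative spin structure. If $K$ is exact and graded, the slice also inherits a primitive and a grading.

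We compare slices by the test curve argument of [BC13], using (F2) in place of an analysis of curves in the product.

**Proposition 3.3.1.** *Let $U_0$, $U$, $E_L$ be as in Claim 3.2.1, and fix a primitive and a grading on $U$. Let $K\subset\{|y|<1/10\}\times U_0$ be an exact graded Lagrangian. Let $0<\tau_0<\tau_1<1/2$ be regular values whose slices $L_0,L_1$ have clean self-intersections and are transverse to each other. Suppose that:*

- *$|y|\le\eta$ on $K$ over a neighborhood of $[\tau_0,\tau_1]$, with $\eta$ small; and*
- *for some $E\le E_L$, the Lagrangian $K$ has no generator of degree $2$ with action in $(0,E)$.*

*Then there are $E$-objects $(L_0,b_0)$ and $(L_1,b_1)$ which are $O(\eta)$-isomorphic modulo $T^E$, with a universal implied constant. Each $b_i$ is a sum of terms $T^{\mathfrak a(g)}g$, where $g$ has degree $1$ and action in $(0,E)$.*

*Proof.* Let $C_0$ be the circle $\tau=\tau_0$. Let $C_1$ be the graph $\tau=\tau_0+\theta'(y)$ of the derivative of a Morse function $\theta$ with oscillation $O(\eta)$. We choose $\theta$ so that:

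- $\theta'=\tau_1-\tau_0$ for $|y|\le2\eta$;
- $0<\theta'\le\tau_1-\tau_0$ for $|y|\le1/10$; and
- $|\theta'|=O(\eta)$ for $|y|\ge3\eta$.

Then $C_i\times_\Sigma K=L_i$. By (F3), $C_0$ and $C_1$ are $O(\eta)$-isomorphic.

These curves and the projection of $K$ all miss the disk $\Delta$ of radius $1/10$ about $(3/4,1/2)$. By the open mapping theorem, a holomorphic curve in $\Sigma$ of area less than $1/100$ with boundary outside $\Delta$ also misses $\Delta$. Give $\Sigma\setminus\Delta$ the constant grading, and a primitive for which $C_0$ and $\{y=0\}$ are exact. Then $C_0$, $C_1$ and $K$ are exact and graded.

Together with Claim 3.2.1(a), this shows that (★) holds for the operations on $K$ and for the tri-module. In particular $m_0\equiv0\bmod T^E$ on $K$, since $m_0$ has degree $2$ and positive action. We equip $K$, $C_0$ and $C_1$ with the zero cochain and work modulo $T^E$.

Normalize $\mathbf 1_i\in CF(C_i,K,L_i)$ to have degree and action zero. By (F2), the equation
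$$\sum_k\mathfrak n(\mathbf 1_i;b_i,\dots,b_i)\equiv0$$
has a unique solution $b_i$ of positive valuation, found order by order. By (★), the error at each order is a sum of terms $T^{\mathfrak a(g)}g$ of degree $1$. So $b_i$ has the stated form. The tri-module relation gives $\mathfrak n^{b_i}(\mathbf 1_i;m_0^{b_i})\equiv0$, and hence $m_0^{b_i}\equiv0$ by (F2).

By (F2) again, $\mathbf 1_i$ identifies the cohomology of $CF(C_i,K,\cdot)$ with the module $H_E((L_i,b_i),\cdot)$ on our two objects. The morphisms between $C_0$ and $C_1$ induce maps between these modules, whose compositions are multiplication by $T^{O(\eta)}$. The Yoneda lemma gives $\varphi$ and $\psi$. ∎

## 4. Surgery along the rim of a crater

### 4.1. The trace cobordism

**Definition 4.1.1.** A *surgery datum* on $\mathbb R^r$ consists of a nondegenerate quadratic form $Q$, a function $f$ equal to $Q$ outside a compact set, and an odd integer $k$. We require $\operatorname{Crit}f=P\sqcup Z$, where:

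- The *rim* $P$ is compact and connected. A neighborhood of $P$ has coordinates $(u,s)$, with $u$ in a manifold and $s\in\mathbb R^k$, in which
$$f=f(P)+h(u)-|s|^2,\qquad h\ge0,\qquad P=\{h=0,\ s=0\}.$$
- The *floor* $Z$ is either empty or a connected Morse–Bott manifold of minima with $f(Z)<f(P)$.

Let $S\subset T^*\mathbb R^r$ be the union of the graphs of $\pm dQ$. We give both sheets the orientation and spin structure of $\mathbb R^r$.

**Proposition 4.1.2.** *For every surgery datum and all large $M$, there is an exact graded Lagrangian immersion $K\subset T^*S^1\times T^*\mathbb R^r$ with clean self-intersections, and there are regular values $0<\tau_0<\tau_1<1/2$, with the following properties.*

*(a) $K=S^1\times S$ outside a compact set, and the slice at $\tau_0$ is $S$. Moreover $K$ is the double of a cobordism over which the orientation and spin structure of $S$ extend.*

*(b) The slice $S'$ at $\tau_1$ is obtained by deleting a neighborhood $H$ of $P$ from both sheets and gluing the boundaries by $(u,s)\mapsto(u,-s)$. Its double locus is $Z$, near which it consists of the graphs of $\pm df$.*

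*(c) The components of positive action are as follows. The last of them is the order of the sheets in which the action is a constant minus $2f$.*

| Lagrangian | Locus | Action | Degree |
|---|---|---|---|
| $K$ | origin | $2M$ | $\operatorname{ind}Q+2-k$ |
| $K$ | $Z$ | positive | $r-\dim Z+k$ |
| $S$ | origin | $a$ | $\operatorname{ind}Q+1-k$ |
| $S'$ | $Z$ | $\alpha$ | $r-\dim Z+k-1$ |

*(d) The number $a$, and a bound for $|y|$ near $[\tau_0,\tau_1]$, are independent of $M$.*

*Proof.* We first construct a cobordism $K_0$ over an interval, with parameter $t\in[-1,2]$. Fix a small $\delta>0$. Let $\mu(t)$ be $0$ for $t\le0$ and $1$ for $t\ge1/2$. Choose $\gamma(t)$ with $\gamma'<-|\mu'|\max|f-Q|$ and
$$\gamma(-1)=M+f(P),\qquad\gamma(0)>f(P),\qquad\gamma(1/2)>\delta,\qquad-\delta<\gamma(2)<\gamma(1)<0.$$
We take $\gamma$ to be independent of $M$ on $[-1/2,2]$.

Let $\chi:\mathbb R^r\to[0,1]$ have compact support, and equal $1$ on a ball $D$ containing the origin and the support of $f-Q$ in its interior. Choose $\chi$ to vary so slowly that $|\gamma(t)-\gamma(0)|\,|d\chi|<|dQ|$ outside $D$. Put
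$$G(q,t)=Q+\mu(t)(f-Q)+(\gamma(t)-\gamma(0))\chi+\gamma(0)-f(P).$$
The graphs of $\pm dG$ are disjoint, since $\partial_tG<0$ on $D$ and $d_qG\ne0$ outside $D$.

*The surgery.* For $t\ge1/2$ and near $P$, we have $G=h(u)-|s|^2+\gamma(t)$. Apply the symplectic change of coordinates $(s,p_s)\mapsto(-p_s/2,2s)$. The sheets become the graphs of $\pm d(\rho+\gamma)$, where $\rho=h+|s|^2$. The new base coordinate is $s$ on one sheet and $-s$ on the other.

Choose $\Gamma:[0,\infty)\to[0,\infty)$ with $\Gamma(x)=x^{3/2}$ near $0$, $\Gamma(x)=x$ for $x\ge\delta$, and $0<\Gamma'\le2$ for $x>0$. Replace the two sheets by the graphs of
$$\pm d\,\Gamma(\rho+\gamma(t))\qquad\text{over }\{\rho+\gamma(t)\ge0\}.$$
This changes them only over $\{\rho\le2\delta\}$. For small $\delta$ the change takes place inside our chart, and the only critical points of $\rho$ in this region are those of $P$.

The new sheets join along the hypersurface $x_0^2=\rho+\gamma(t)$, with momenta $\frac32x_0\,d(\rho+\gamma)$. This is the fold model of [ALP, Hau, Hic], with $\rho$ in place of a quadratic form. Since $\gamma'\neq0$, the result $K_0$ is smooth and embedded. Its slice at $t=0$ is $S$. Its slice at $t=1$ is as in (b), with $H=\{\rho\le-\gamma(1)\}$.

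*Orientation and spin structure.* Up to homotopy, $K_0$ consists of two copies of $\mathbb R^r$ joined by a cylinder on $H$. Across this cylinder, the tangent bundle is glued by the product of the reflections in the global vector fields $\partial_{s_1},\dots,\partial_{s_k},\partial_t$. Since $k+1$ is even, the Clifford product of these fields lifts the gluing map to $\operatorname{Spin}(r+1)$. So the orientation and spin structure extend.

*Gradings.* Since $H$ is connected, $K_0$ is simply connected, and hence graded. The constant of §2.2 is $c=1$ in the new chart. Morse indices in the original chart are larger by $k$, so there $c=1-k$.

*Doubling.* Pull $K_0$ back along $t=(1-3\cos2\pi\tau)/2$. This gives an immersion $K$ over $S^1$, with bottlenecks in the sense of [MW] at $\tau=0$ and $\tau=1/2$. Let $\tau_0,\tau_1\in(0,1/2)$ correspond to $t=0,1$.

The double loci of $K$ are the critical loci of $G(q,t(\tau))$ which survive the surgery. One is the origin at $\tau=0$, where $G=M$ and the index is $\operatorname{ind}Q+1$. The other is $Z$ at $\tau=1/2$, where $G<0$ and the index is $0$. On $S$ we have $G=\gamma(0)-f(P)>0$ at the origin, and on $S'$ we have $G<0$ along $Z$. The table now follows from §2.2, and (d) holds by construction. ∎

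Rescaling $T^*\mathbb R^r$ by $\epsilon$ and $y$ by $\epsilon^2$ multiplies all actions by $\epsilon^2$. For small $\epsilon$, the rescaled model can therefore be implanted in $S^1\times L$, using any chart which identifies two sheets of $L$ with $S$ as oriented spin manifolds. The same applies to the product of the model with the zero section of a cotangent bundle.

The implanted Lagrangian is oriented and relatively spin by (a). It is exact and graded if, in Claim 3.2.1(b), we prescribe the action and degree that the double locus has in the rescaled model.

### 4.2. Craters

**Claim 4.2.1.** *There are surgery data on $\mathbb R^n$ with $k=1$ of the following types.*

- *$\mathsf V_m$, for $1\le m\le n-2$: here $\operatorname{ind}Q=m+1$, the rim is a round sphere $S^m$, and the floor is a point.*
- *$\mathsf W$, for $n\ge4$: here $\operatorname{ind}Q=2$, the rim is homotopy equivalent to $S^1\vee S^1$, and the floor is a circle.*

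*Proof.* It suffices to find $f$ for which $f-Q$ and its gradient are bounded. Cutting off $f-Q$ at a large radius then creates no critical points.

Let $Q=-|w|^2+|v|^2$, with $w\in\mathbb R^{m+1}$. Let $g$ be an even function on $\mathbb R$, equal to $-x^2$ at infinity. We ask that its only critical points in $[0,\infty)$ be a nondegenerate minimum at $0$ and a nondegenerate maximum at $1$. Then $f=g(|w|)+|v|^2$ gives $\mathsf V_m$.

For $\mathsf W$, take $m=1$. Let $Z_0\subset\mathbb R^{n-2}$ be a circle through $0$ inside the open unit ball. Choose functions as follows.

- $\sigma(v)\ge0$ has a Morse–Bott zero exactly on $Z_0$. It equals a constant $\sigma_1>\max_{x\ge0}g'(x)$ outside a compact subset of the open unit ball, and has no critical values in $(0,\sigma_1)$.
- $\kappa(v)$ is a nondecreasing function of $|v|$. It equals $|v|^2$ for $|v|\le2$, and is constant at infinity.
- $\zeta(v)$ is a function of $|v|$ which vanishes for $|v|\le1$ and has positive derivative for $|v|>1$. It equals $|v|^2-\mathrm{const}$ at infinity.
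- $A(w_1)$ and $B(w_1)$ are bounded, with bounded derivatives. We have $A>0$, $A'>0$, and $A'=1$ on $[-1,0]$. We have $B=0$ for $w_1\le0$, and $B'>0$ for $w_1>0$.

For a large constant $N$, put
$$f=g(|w|)+\sigma(v)A(w_1)+N\kappa(v)B(w_1)+\zeta(v).$$
The equation $\partial_wf=0$ reads $\nabla_w\, g(|w|)+(\lambda,0)=0$, where $\lambda=\sigma A'+N\kappa B'\ge0$.

Suppose that $\lambda>0$. Then $w_2=0$, and either $-1<w_1<0$ or $w_1>1$.

- If $-1<w_1<0$, then $0<\sigma=g'(|w_1|)<\sigma_1$. So $\partial_vf=A\,d\sigma\ne0$.
- If $w_1>1$, then $v\neq0$. The radial derivative of $f$ in $v$ is positive for $|v|>1$. For $|v|\le1$ it is at least $2NB(1)|v|-(\sup A)|d\sigma|$. This is positive for large $N$, because $|d\sigma|=O(|v|)$.

So $\lambda=0$ at every critical point. This gives $\operatorname{Crit}f=Z\sqcup P$, where
$$Z=\{0\}\times Z_0,\qquad P=\big(\{|w|=1,\ w_1\le0\}\times Z_0\big)\cup\big(\{|w|=1\}\times\{0\}\big).$$
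The normal Hessian along $Z$ is positive definite, and $f(Z)=g(0)<g(1)=f(P)$. The set $P$ is an annulus with an arc attached.

Along $P$, the second derivative of $f$ in $|w|$ is $g''(1)<0$. The Morse lemma with parameters $u=(w/|w|,v)$ gives $f=g(1)+h(u)-s^2$ near $P$. Comparing with the value of $f$ at $|w|=1$ shows that $h\ge\sigma A+N\kappa B\ge0$. Hence $h$ vanishes exactly on $P$. ∎

We say that a datum *fits* a double point of $L$ if some Darboux chart identifies the two oriented sheets with $S$. A transverse pair of sheets can be written as the graphs of $\pm dQ$ with $Q$ of any index. The coordinate change used in Proposition 4.1.2, applied in one variable, changes the index by one and reverses the projected orientation of one sheet. Exchanging the names of the sheets replaces $Q$ by $-Q$. It follows that:

- if $n$ is odd, $\mathsf V_1$ fits every double point;
- if $n$ is even, then either $\mathsf V_1$ and $\mathsf W$ both fit, or $\mathsf V_2$ fits; and
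- if $n$ is even, $\mathsf W$ fits the double point created by $\mathsf V_2$, since there the index is $0$.

**Claim 4.2.2.** *Let $L$ be connected, and let $L'$ be the slice obtained by implanting $\mathsf V_1$ or $\mathsf W$. Then $\beta(L')=\beta(L)+2\beta(Z)+2$.*

*Proof.* The small sublevel sets of $\rho$ are nested and isotopic, and their intersection is $P$. So $H$ has the cohomology of $P$, and $\beta(H)=\beta(Z)+1$.

Let $W=S^n\setminus\operatorname{int}H$. Glue two copies of $W$ by the reflection $s\mapsto-s$ of $\partial H$ to obtain a closed manifold $Y$. Then $L'$ is obtained from $L\sqcup Y$ by two oriented connected sums, so $\beta(L')=\beta(L)+\beta(Y)$.

The reflection preserves the kernel of $H_*(\partial H)\to H_*(W)$. For $n\ge4$, Alexander duality and Mayer–Vietoris show that this kernel consists of all classes in degrees other than $0$ and $n-2$. For $n=3$, it is spanned by the fundamental class and a longitude in $\{s=0\}$. By Mayer–Vietoris, $Y$ therefore has the same Betti numbers as the double of $W$. Hence $\beta(Y)=2\beta(W)=2\beta(H)$. ∎

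## 5. Removing self-intersections

Throughout this section $n\ge3$. Constants implied by $O(\cdot)$ do not depend on $\epsilon$.

### 5.1. Trading a double point for topology

**Proposition 5.1.1.** *Let $(L,b)$ be a brane, and let $x$ be a double point which one of the data of Claim 4.2.1 fits. Let $L'$ be a small generic Hamiltonian perturbation of the slice obtained by implanting this datum at scale $\epsilon$. There is $E>0$ such that, for all small $\epsilon$, the pair $(L',0)$ is an $E$-object which is $O(\epsilon^2)$-isomorphic to $(L,b)$ modulo $T^E$.*

*In particular, for small $\epsilon$ some bounding cochain on $L'$ makes it isomorphic to $(L,b)$.*

*Proof.* Take $E=\min(E_L,\operatorname{val}b)$ and fix $M$. In Claim 3.2.1(b), give $x$ its action and degree in the rescaled model. Give the other double points action zero and degrees in $[0,n]$.

Implant the model in $S^1\times L$. Then apply the flow of a Hamiltonian $\theta(\tau)\,\phi$, where $\theta$ is $0$ near $\tau_0$ and $1$ near $\tau_1$, and $\phi:X\to\mathbb R$ is generic and very small. The result $K$ is exact and graded, has slices $L$ and $L'$, and satisfies $|y|=O(\epsilon^2)$.

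We have $k=1$, $\operatorname{ind}Q\ge2$ and $n-\dim Z\ge3$. By Proposition 4.1.2(c), the generators of positive action have degree at least $3$ on $K$, and degree at least $2$ on both slices. So Proposition 3.3.1 applies, and gives $b_0=b_1=0$. Since $b\equiv0\bmod T^E$, this proves the first statement. The second follows from Proposition 3.1.2. ∎

### 5.2. The floor is exact

In this subsection $L$ is connected. The datum is $\mathsf V_1$ if $n$ is odd, and $\mathsf W$ if $n$ is even. Then $j=n-\dim Z$ is odd and satisfies
$$j\ge3,\qquad 2j-1>n.$$
We keep the actions and degrees used in the last proof. The double locus $Z$ of $L'$ gives two components of $L'\times_XL'$. Let $Z^+$ be the one of positive action. It has degree $j$, and we write $\alpha=O(\epsilon^2)$ for its rescaled action. The other one has action $-\alpha$, and all remaining generators have action zero. Every generator has degree at most $n$.

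**Claim 5.2.1.** *Let $\epsilon$ be small, and let $u$ be a closed $0$-form on $Z^+$ with values in $\Theta$. There is a cochain $c$ of action zero and degree $j-1$ with $m_1(c)\equiv T^\alpha u\bmod T^E$.*

*Proof.* Write $\Omega=\Omega_-\oplus\Omega_0\oplus\Omega_+$ for the real span of the generators of $L'$, split by action. By (★), $m_1$ involves only the powers $1$, $T^\alpha$ and $T^{2\alpha}$ modulo $T^E$. Setting $T=1$ gives a differential on $\Omega$ which does not decrease action, and whose action-preserving part is $\pm d$.

The maps $g\mapsto T^{\alpha\pm\mathfrak a(g)}g$ are chain maps in the two directions between $\Omega\otimes R_E$ and $CF(L',L')\otimes R_E$. Their compositions are $T^{2\alpha}$.

Let $L$ have $\nu$ double points. By §3.2, $H_E(L,L)$ is free of rank $\beta(L)+2\nu$. By Proposition 5.1.1, multiplication by $T^{O(\epsilon^2)}$ on $H(\Omega)\otimes R_E$ factors through this free module. Since $\Lambda_0$ is a valuation ring, a finitely generated submodule of $R_E^{\,p}$ is generated by $p$ elements. For small $\epsilon$ we conclude that
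$$\dim H(\Omega)\le\beta(L)+2\nu.\tag{5.1}$$

Let $h_-,h_0,h_+$ be the dimensions of the de Rham cohomologies of the three summands. We have $h_\pm\le\beta(Z)$. By Claim 4.2.2,
$$h_0=\beta(L')+2(\nu-1)=\beta(L)+2\nu+2\beta(Z).$$
Let $\partial:H(\Omega_0)\to H(\Omega_+)$ be the connecting map. The long exact sequences of $\Omega_+\subset\Omega_0\oplus\Omega_+\subset\Omega$ give
$$\dim H(\Omega)\ge h_0+h_+-2\operatorname{rk}\partial-h_-.$$
Comparing with (5.1), we find
$$2\operatorname{rk}\partial\ \ge\ 2\beta(Z)+h_+-h_-\ \ge\ 2h_+.$$
So $\partial$ is surjective. As $\Omega_+$ vanishes in degree $j-1$, the form $u$ is the differential of an element $c\in\Omega_0$ of that degree. ∎

**Claim 5.2.2.** *For $u$ as above and any $a>0$, the pair $(L',T^au)$ is an $E$-object which is $4\alpha$-isomorphic to $(L',0)$ modulo $T^E$.*

*Proof.* We work modulo $T^E$, where (★) applies. We have $m_0=0$. We also have $m_1(u)=0$, since $u$ is closed and has maximal action. For $p\ge2$, the term $m_p(u,\dots,u)$ has degree at least $2j>n$, so it vanishes. Thus $(L',T^au)$ is an $E$-object.

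An operation with one input $c$, and whose other inputs are one or more copies of $u$, has degree at least $2j-1>n$. It therefore vanishes. By Claim 5.2.1 and unitality, the even elements
$$\varphi=T^\alpha\mathbf e-T^ac,\qquad\psi=T^\alpha\mathbf e+T^ac$$
are closed morphisms from $(L',0)$ to $(L',T^au)$ and back.

Each of their two compositions has the form $T^{2\alpha}\mathbf e+\xi$, where every term of $\xi$ has two inputs $c$. These terms have degree at least $2j-2$. Since $4j-4>n$, we have $\xi^2=0$. Replacing $\psi$ by its composition with $T^{2\alpha}\mathbf e-\xi$ makes both compositions equal to $T^{4\alpha}\mathbf e$. ∎

### 5.3. Proof of the main theorems

**Proposition 5.3.1.** *Let $(L,b)$ be a connected brane. Let $x$ be any double point if $n$ is odd, or a double point which $\mathsf W$ fits if $n$ is even. Then $(L,b)$ is isomorphic to a connected brane $(L'',b'')$ with one fewer double point.*

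*Proof.* Construct $L'$ and $E$ as in §5.2. By Proposition 5.1.1 and Claim 5.2.2, every $(L',T^au)$ with $du=0$ is $\ell$-isomorphic to $(L,b)$ modulo $T^E$. Here $\ell=O(\epsilon^2)$ is independent of $a$ and $u$. Fix $\epsilon$ with $4\ell<E$.

We now remove $Z$ by a much smaller surgery. By the Morse–Bott lemma, $f=f(Z)+|s|^2$ on a neighborhood $Z\times\mathbb R^j$ of $Z$. Exchange the names of the two sheets of $L'$. Near $Z$, they become the product of the zero section of $T^*Z$ with the model $S$ for the datum
$$Q=f=-|s|^2\ \text{ on }\mathbb R^j,\qquad k=j.$$
This datum has rim $\{0\}$ and empty floor, and $k$ is odd. The orientations and spin structures of both sheets are pulled back from the base. So we may implant the product model in $S^1\times L'$ at a scale $\epsilon'$.

We perturb as in Proposition 5.1.1. The second slice $L''$ is connected, and its double points are those of $L$ other than $x$. We apply Claim 3.2.1 to $L'$, obtaining a new primitive and grading on a new neighborhood.

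By Proposition 4.1.2(c), the only component of positive action on this cobordism has action $E'=2M\epsilon'^2$. The only one on the slice $L'$ is $Z^+$, which now has degree $1$ and an action $a$. There are none on $L''$. By Proposition 4.1.2(d), both $a/\epsilon'^2$ and the bound $\eta/\epsilon'^2$ are independent of $M$.

First choose $M$ so large that $E'>a$ and $E'>4\ell'$, where $\ell'=O(\eta)$ is the loss in Proposition 3.3.1. Then choose $\epsilon'$ so small that $E'<\min(E_{L'},E/2)$. These choices are purely geometric. We make them first, and then fix one $A_\infty$ category containing $L$, $L'$ and $L''$.

Proposition 3.3.1 gives a $0$-form $u$ on $Z^+$ such that $(L',T^au)$ and $(L'',0)$ are $E'$-objects, $\ell'$-isomorphic modulo $T^{E'}$. The coefficient of $T^a$ in the curvature of $(L',T^au)$ is $\pm du$, so $du=0$.

By the first paragraph and Proposition 3.1.2, there is a bounding cochain $b'\equiv T^au\bmod T^{E/2}$ with $(L',b')\cong(L,b)$. Since $E'<E/2$, the object $(L',b')$ is $\ell'$-isomorphic to $(L'',0)$ modulo $T^{E'}$. A second application of Proposition 3.1.2 gives $b''$. ∎

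The form $u$ counts the teardrops of [Hic, §4.4]. We did not need its value.

**Theorem 5.3.2.** *Let $n\ge3$, and let $(L,b)$ be a brane with connected image. Every neighborhood of the image contains a connected embedded Lagrangian, homologous to $L$, with a bounding cochain making it isomorphic to $(L,b)$.*

*Proof.* If $L$ is disconnected, then some double point lies on two different components. One of $\mathsf V_1,\mathsf V_2$ fits this point. Proposition 5.1.1 gives an isomorphic brane in which the two components have been joined. Repeating this, we may assume that $L$ is connected.

If $n$ is even, apply Proposition 5.1.1 with $\mathsf V_2$ at each double point which $\mathsf W$ does not fit. Afterwards $\mathsf W$ fits every double point.

Now apply Proposition 5.3.1 until no double points remain. Each of the finitely many steps takes place in an arbitrarily small neighborhood of the previous Lagrangian. Each is realized by an oriented cobordism, and so preserves the homology class. ∎

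**Theorem 5.3.3.** *Let $n\ge3$. Every twisted complex of branes in $X$ is isomorphic to a connected embedded Lagrangian with a bounding cochain.*

*Proof.* The shift of a brane is given by reversing its orientation. By (F3), we may move the constituents $(L_i,b_i)$ of the twisted complex into general position. Its differential $\delta$ is strictly triangular. After conjugating by a diagonal matrix of powers of $T$, we may assume that $\delta$ has positive valuation. Then $\sum b_i+\delta$ is a bounding cochain on $\bigsqcup L_i$, and this brane is the given twisted complex.

If the image of this brane is disconnected, the brane is a direct sum indexed by the components of the image. Since $X$ is connected, we may move one summand by a Hamiltonian diffeomorphism so that it meets another, in general position. By (F3), this does not change the isomorphism class. After finitely many such moves the image is connected, and Theorem 5.3.2 applies. ∎

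**Remark 5.3.4.** Theorem 5.3.2 also holds for weak bounding cochains, where $m_0^b=\lambda\mathbf e$, and it preserves $\lambda$. At each step $\lambda\equiv0\bmod T^E$. In Proposition 3.1.2, one subtracts $\lambda\mathbf e$ from the first component of $F$. The identity $DF=0$ still holds, by unitality.

## 6. Applications and limits

### 6.1. Consequences

**Corollary 6.1.1.** *Let $n\ge3$.*

1. *Up to isomorphism, connected embedded branes are closed under direct sums and mapping cones.*
2. *The endomorphism algebra of any twisted complex of branes is the Floer cohomology of a connected embedded Lagrangian. This includes every matrix algebra over the Floer cohomology of a brane.*
3. *Given finitely many branes with nonzero Floer cohomology, there is a connected embedded Lagrangian which cannot be Hamiltonian displaced from any one of them.*
4. *Suppose that the composition of a brane with an unobstructed Lagrangian correspondence to $X$ is transverse and has transverse double points. Then it is isomorphic to a connected embedded brane.*

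*Proof.* Parts (1) and (2) are immediate from Theorem 5.3.3. For (3), represent the direct sum of the given branes by an embedded one, and use (F3). For (4), the composition is a brane by [Fuk, Theorem 1.5]. ∎

### 6.2. Sharpness

**Proposition 6.2.1.** *Let $\mathcal S$ be a nonzero object. If $n\le2$, then $\mathcal S\oplus\mathcal S$ is not isomorphic to an embedded brane. The same holds for every $n$ in the $\mathbb Z$-graded category.*

*Proof.* An embedded brane is the direct sum of its components, and there are no morphisms between different components. If $L$ is connected and $n\le2$, then
$$\dim HF^{\mathrm{even}}(L,L)\le\dim H^{\mathrm{even}}(L)\le2.$$
A unital algebra of dimension at most two is commutative. So the even endomorphisms of any embedded brane commute. Those of $\mathcal S\oplus\mathcal S$ form a $2\times2$ matrix algebra over a nonzero algebra, and do not commute. In the $\mathbb Z$-graded case, argue in the same way using $\dim HF^0(L,L)\le1$. ∎

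In our construction the $\mathbb Z$-grading is lost in Proposition 5.3.1, where a component of degree $j$ is regraded to have degree $1$.

We make no claim about idempotent summands of twisted complexes. Our cobordisms are only shown to be unobstructed modulo a power of $T$, so we also do not claim that a brane and its embedded representative are joined by an unobstructed cobordism.

## References

- [AJ] M. Akaho and D. Joyce, *Immersed Lagrangian Floer theory*, J. Differential Geom. 86 (2010).
- [ALP] M. Audin, F. Lalonde and L. Polterovich, *Symplectic rigidity: Lagrangian submanifolds*, in Holomorphic curves in symplectic geometry, Birkhäuser, 1994.
- [AS] D. Auroux and I. Smith, *Fukaya categories of surfaces, spherical objects, and mapping class groups*, arXiv:2006.09689.
- [BC13] P. Biran and O. Cornea, *Lagrangian cobordism. I*, J. Amer. Math. Soc. 26 (2013).
- [BC20] P. Biran and O. Cornea, *A Lagrangian pictionary*, arXiv:2003.07332.
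- [DR] G. Dimitroglou Rizell, *Legendrian ambient surgery and Legendrian contact homology*, J. Symplectic Geom. 14 (2016).
- [EEMS] T. Ekholm, Y. Eliashberg, E. Murphy and I. Smith, *Constructing exact Lagrangian immersions with few double points*, Geom. Funct. Anal. 23 (2013).
- [FOOO07] K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, *Lagrangian surgery and holomorphic discs*, unpublished Chapter 10 of [FOOO09], 2007.
- [FOOO09] K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, *Lagrangian intersection Floer theory: anomaly and obstruction*, AMS/IP, 2009.
- [Fuk] K. Fukaya, *Unobstructed immersed Lagrangian correspondence and filtered $A_\infty$ functor*, SIGMA 21 (2025), 031; arXiv:1706.02131.
- [Hau] L. Haug, *Lagrangian antisurgery*, Math. Res. Lett. 27 (2020).
- [Hic] J. Hicks, *Lagrangian cobordisms and Lagrangian surgery*, arXiv:2102.10197.
- [Joy] D. Joyce, *Conjectures on Bridgeland stability for Fukaya categories of Calabi–Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow*, arXiv:1401.4949.
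- [Li] Y. Li, *Thomas–Yau conjecture and holomorphic curves*, EMS Surv. Math. Sci. 12 (2025).
- [MW] C. Y. Mak and W. Wu, *Dehn twist exact sequences through Lagrangian cobordism*, Compos. Math. 154 (2018).
- [PW] J. Palmer and C. Woodward, *Invariance of immersed Floer cohomology under Lagrangian surgery*, arXiv:1903.01943.
- [Pol] L. Polterovich, *The surgery of Lagrange submanifolds*, Geom. Funct. Anal. 1 (1991).
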